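# The quadric is the mildest singularity: a proof of the Watanabe–Yoshida conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Watanabe–Yoshida conjecture in every dimension and every positive characteristic: among non-regular formally unmixed local rings, the ordinary double point is the unique minimizer of the Hilbert–Kunz multiplicity. We also show that it is the unique maximizer of the F-signature. In characteristic zero, the same construction shows that it is the unique maximizer of the normalized volume among singular klt germs.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Noetherian local ring of characteristic $p>0$ and dimension $d\ge1$. For a power $q$ of $p$, put $h_q(R)=\ell(R/\mathfrak m^{[q]})$. The Hilbert–Kunz multiplicity is $e_{HK}(R)=\lim h_q(R)/q^d$. We write $s(R)$ for the F-signature.

A quadratic form is *degenerate* if, over the algebraic closure, it has a *singular vector*: a nonzero vector at which the form and all its partial derivatives vanish. We call $R$ an *ordinary double point* if $\widehat R$ is a hypersurface of multiplicity two whose equation has nondegenerate quadratic part. Over an algebraically closed field there is exactly one such complete ring of dimension $d$ [GK], denoted $Q_d$. For $p\neq2$ its equation is $y_0^2+\dots+y_d^2$. Let $Q_d'$ be the $A_2$ singularity, whose equation is $y_d^3$ plus a nondegenerate quadratic form in $y_0,\dots,y_{d-1}$.

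Watanabe and Yoshida [WY, Conjecture 4.2] conjectured that every non-regular formally unmixed $R$ satisfies $e_{HK}(R)\ge e_{HK}(Q_d)$, with equality only for ordinary double points. Mondal and Trivedi [MT] proved an asymptotic toric statement in the spirit of this conjecture. The companion inequality $s(R)\le s(Q_d)$ was conjectured in [JNSWY, Conjecture 2.10].

**Previous results.** The Watanabe–Yoshida inequality was known for $d\le7$ [WY, AE2, AC], for multiplicity at most five [AE2], and for complete intersections [ES]. Castillo-Rey [CR] settled the equality case in these ranges and treated $p=2$, except when $d=7$. For arbitrary rings, the known bounds were of the size $1+1/(d!\,d^d)$ [AE1, CDHZ].

**Theorem A.** *Let $R$ be a non-regular formally unmixed local ring of characteristic $p>0$ and dimension $d\geq1$. Then $h_q(R)\ge h_q(Q_d)$ for every $q$. Moreover,*
$$e_{HK}(R)\ge e_{HK}(Q_d),\qquad s(R)\le s(Q_d)=2-e_{HK}(Q_d).$$

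**Theorem B.** *If in addition $d\ge2$ and $R$ is not an ordinary double point, then*
$$\min\{e_{HK}(R),\,2-s(R)\}\ \ge\ \tfrac12\big(e_{HK}(Q_d)+e_{HK}(Q'_d)\big)\ >\ e_{HK}(Q_d).$$

The remaining part of the conjecture concerns only the quadric. It states that $e_{HK}(Q_d)\ge1+c_d$, where $\sec t+\tan t=\sum c_dt^d$. This is known by work of Trivedi, Meng and Castillo-Rey; see [Me, CR]. Thus the whole conjecture holds, and every $R$ in Theorem A satisfies $e_{HK}(R)\ge1+c_d$, where $c_d\sim2(2/\pi)^{d+1}$.

The method also proves the volume gap conjecture of Spotti and Sun [SS].

**Theorem C.** *Let $o\in X$ be a singular point of a complex klt variety of dimension $d\ge2$. Then $\widehat{\rm vol}(o,X)\le2(d-1)^d$, with equality exactly when $o$ is an ordinary double point.*

The cases of Theorem C previously known to me are $d\le3$ [LX2], local complete intersections [Liu], and toric singularities [MS]. By [SS], the conjecture implies that the K-moduli and GIT moduli of cubic hypersurfaces agree. That application is the subject of a recent paper of Pan and Wu [PW]. I have not seen it and claim no priority over it.

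**The idea.** Enescu and Shimomoto [ES] deform a complete intersection to a quadric. A general singularity need not deform at all, so we move points instead. Let two smooth points collide at the singular point, with limiting secant transverse to both limiting tangent spaces. Take a tangent hyperplane at each point. The product of their equations vanishes doubly at both points. We use it to deform a union of two copies of $\operatorname{Spec}R$, inside $\operatorname{Spec}R[w]$, to a hypersurface with two singular points. Semicontinuity then gives $2h_q(R)\ge2h_q(Q_d)$.

We use the following known facts. In (F1) and (F2), $S=K[[y_0,\dots,y_d]]/(G)$, where $K$ is algebraically closed of characteristic $p$ and $0\ne G\in(y)^2$.

* **(F1)** $h_q(S)\ge h_q(Q_d)$. Indeed, adding a general multiple of a nondegenerate quadratic form to $G$ produces $Q_d$, and colength is upper semicontinuous (cf. [ES]).
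* **(F2)** If $d\ge2$ and the quadratic part of $G$ is degenerate, then $e_{HK}(S)\ge e_{HK}(Q_d')>e_{HK}(Q_d)$ [CR, Theorem A].
* **(F3)** $s(R)=0$ unless $\widehat R$ is a normal domain. A hypersurface of multiplicity two has $s=2-e_{HK}$. See [JNSWY, §2].

## 2. Pairs of colliding points

Let $k$ be an uncountable algebraically closed field, of any characteristic in this section. Let
$$R=k[[X_1,\dots,X_n]]/\mathfrak a$$
be reduced, equidimensional of dimension $d\geq 1$, and not regular. Its multiplicity $e$ is at least $2$.

Choose general $k$-linear forms $x=(x_1,\dots,x_d)$ in the $X_j$. They generate a reduction of $\mathfrak m$, and the $dx_i$ are a basis of the continuous differentials at each generic point. Thus $R$ is finite, torsion-free and generically étale of rank $e$ over $A=k[[x]]$. It is generated as an $A$-algebra by the $X_j$.

Let $K$ be an algebraic closure of $\operatorname{Frac}A$, and let $L\subset K$ be the separable closure. There are exactly $e$ homomorphisms of $A$-algebras $\sigma:R\to L$. We call them *sheets*.

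Let $u=(u_1,\dots,u_d)$ be variables. By separability, the Taylor map $g(x)\mapsto g(x+u)$ on $A$ extends uniquely to a homomorphism $\Phi:L\to L[[u]]$ with $\Phi(c)(0)=c$. For $r\in R$ write
$$r_\sigma(u)=\Phi(\sigma r)=\sigma r+r_{\sigma,1}+r_{\sigma,2}+\cdots,$$
where $r_{\sigma,i}$ is homogeneous of degree $i$ in $u$. We extend $r\mapsto\sigma r$ and $r\mapsto r_\sigma$ by $K$-linearity to $R\otimes_kK$.

**Definition 2.1.** A *pair* consists of a valuation ring $(V,\mathfrak n,\kappa)$ of $K$ dominating $A$, of any rank, two sheets $\sigma,\tau$, and a $V$-linear form $z$ in the $X_j$, such that:

1. $\delta:=\sigma z-\tau z$ is nonzero, and $\sigma X_j-\tau X_j\in\delta V$ for all $j$;
2. the linear forms $\alpha:=z_{\sigma,1}$ and $\beta:=z_{\tau,1}$ have coefficients in $V$.

By integrality, each sheet maps $R$ into $V$ and $\mathfrak m$ into $\mathfrak n$. Hence $\delta\in\mathfrak n$, and $\sigma r-\tau r\in\delta V$ for all $r\in R$.

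Fix a valuation $v$ of $K$ extending the order valuation of $A$.

**Lemma 2.2.** *Let $x$ be general and let $V$ be the valuation ring of $v$. Any two distinct sheets form a pair, with $z$ any coordinate $X_j$ that minimizes $v(\sigma X_j-\tau X_j)$.*

*Proof.* Only condition (2) needs proof. Consider the Rees valuations $\nu$ of $\mathfrak m$ on the irreducible components of $\operatorname{Spec}R$. There are finitely many, and they do not depend on $x$. For each $\nu$, the $dX_j$ span a free module of rank $d$ over the valuation ring of $\nu$, inside the space of differentials. Since $k$ is infinite, $d$ general $k$-linear combinations of the $dX_j$ form a basis of this module. Thus $\nu(\partial X_j/\partial x_i)\ge0$ for all $\nu,i,j$.

Since $(x)$ is a reduction of $\mathfrak m$, the normalized blowup of $\mathfrak m$ is the normalization of the blowup of $\mathfrak m_A$ in the total fraction ring of $R$. Hence each $v\circ\sigma$ is one of the $\nu$. ∎

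## 3. Proof of Theorem A

Assume now that $\operatorname{char}k=p$. Fix a pair, a new variable $w$, and a quadratic form $N(u,w)$ with coefficients in $\mathfrak n$. For Theorem A one may take $N=0$.

In $R\otimes_kV$ define
$$\tilde u_i=x_i\otimes1-1\otimes x_i,\qquad l=z-\sigma z-\alpha(\tilde u),\qquad l'=z-\tau z-\beta(\tilde u).$$
On either sheet $\tilde u_i$ expands to $u_i$. Also $l_\sigma$ and $l'_\tau$ lie in $(u)^2$. Put
$$F=w^2+(\alpha-\beta)(\tilde u)\,w-ll'+N(\tilde u,w).$$
Since $l'-l=\delta+(\alpha-\beta)(\tilde u)$ and $\delta\in\mathfrak n$,
$$F\equiv(w-l)(w+l')\pmod{\mathfrak n}.\tag{1}$$

Both expansions $F_\sigma,F_\tau\in K[[u,w]]$ are nonzero and lie in $(u,w)^2$. The quadratic part of $F_\sigma$ is $H+N$, where
$$H=w^2+(\alpha-\beta)w-\delta z_{\sigma,2}.\tag{2}$$
Let $S_\sigma=K[[u,w]]/(F_\sigma)$ and $S_\tau=K[[u,w]]/(F_\tau)$. Let $a_q(R)$ be the largest rank of a free summand of $R$ over its subring $R^q$, so that $s(R)=\lim a_q(R)/q^d$.

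**Proposition 3.1.** *For every $q$,*
$$\tfrac12\big(h_q(S_\sigma)+h_q(S_\tau)\big)\le\min\{h_q(R),\ 2q^d-a_q(R)\}.$$

*Proof.* Let $E=K[u]/(u_1^q,\dots,u_d^q)$, and let $\mathcal T$ be the image of the ring homomorphism
$$R\otimes_kV\to E\times E,\qquad r\mapsto(r_\sigma,r_\tau).$$
An element $r^q$ maps to the pair of constants $((\sigma r)^q,(\tau r)^q)$. By condition (1) of Definition 2.1, the image of $R^q\otimes_kV$ is therefore
$$D=\{(b,c)\in V^2:b-c\in\delta^qV\}=V\cdot1\oplus V\cdot z^q.$$
As $R$ is finite over $R^q$, the $V$-module $\mathcal T$ is finite. It is torsion-free, hence free. Its $K$-span is an algebra containing $(1,0)$ and all $(u_i,u_i)$, so it is $E\times E$. Thus $T=\mathcal T/\mathfrak n\mathcal T$ has dimension $2q^d$ over $\kappa$. Put
$$\mu=\dim_\kappa T/z^qT.$$
We prove three inequalities.

*First, $\mu\le h_q(R)$.* For $r\in\mathfrak m$, write $r^q=b+cz^q$ in $D$. The first component shows that $b\in\mathfrak n$. So $T/z^qT$ is a quotient of $(R/\mathfrak m^{[q]})\otimes_k\kappa$.

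*Second, $\mu\le2q^d-a_q(R)$.* The map $R\otimes_{R^q,\sigma}K\to E$ is surjective. Both sides have dimension $q^d$, so it is an isomorphism. The same holds for $\tau$. Hence $\mathcal T$ is the image of
$$R\otimes_{R^q}D\to R\otimes_{R^q}(K\times K).$$
A decomposition $R\cong(R^q)^{\oplus a}\oplus M$ therefore makes $D^{\oplus a}$ a direct summand of the $D$-module $\mathcal T$. Since $z^q\neq0$ in $D/\mathfrak nD$, we get $\dim_\kappa z^qT\ge a$.

*Third, $h_q(S_\sigma)+h_q(S_\tau)\le2\mu$.* The finite $V$-module $\mathcal T[w]/(w^q,F)$ has rank $h_q(S_\sigma)+h_q(S_\tau)$. By Nakayama's lemma and the congruence (1), this rank is at most
$$\dim_\kappa\frac{T[w]}{(w^q,(w-l)(w+l'))}\le\dim_\kappa T/l^qT+\dim_\kappa T/l'^qT.$$
In $T$ we have $\tilde u_i^q=0$, and the scalars $\sigma z,\tau z$ vanish. So $l^q=l'^q=z^q$ in $T$, and the right side is $2\mu$. ∎

**Proof of Theorem A.** Complete $R$ and extend a coefficient field to an uncountable algebraically closed field $k$. This preserves $h_q$, the F-signature [Yao], non-regularity, and whether $R$ is an ordinary double point. It also preserves unmixedness: an unmixed complete ring embeds in a free module over a Noether normalization, and this persists under flat base change.

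Suppose $R_{\rm red}$ is not regular. Lemma 2.2, Proposition 3.1 and (F1) give
$$h_q(R)\ge h_q(R_{\rm red})\ge h_q(Q_d).$$

Suppose instead that $R_{\rm red}=R/\mathfrak p$ is regular. Then $R_{\mathfrak p}$ is not a field, by unmixedness. Write $\mathfrak m=\mathfrak p+(x_1,\dots,x_d)$. For $q>1$, the module $M=R/\mathfrak p^{[q]}$ has rank at least $2$ over $k[[x]]$. Hence
$$h_q(R)=\ell(M/(x)^{[q]}M)\ge2q^d\ge h_q(Q_d).$$

For the F-signature, (F3) lets us assume that $R$ is a domain. Proposition 3.1 and (F1) then give $a_q(R)\le2q^d-h_q(Q_d)$. Divide by $q^d$ and pass to the limit. ∎

## 4. Proof of Theorem B

Call a pair *degenerate* if $H+N$ is degenerate for some quadratic form $N$ with coefficients in $\mathfrak n$, where $H$ is given by (2).

**Proposition 4.1.** *If $R$ is a domain as in §2, of characteristic $p$, with $d\ge2$ and $e\ge3$, then it has a degenerate pair.*

**Proof of Theorem B, assuming Proposition 4.1.** Extend the field as before. The bound to be proved is at most $2$. If $R$ is not a domain, then $e_{HK}(R)\ge2$ by the associativity formula, and $s(R)=0$.

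If $R$ is a domain with $e\ge3$, apply Proposition 3.1 to a degenerate pair. Use (F2) for $S_\sigma$ and (F1) for $S_\tau$.

Finally, let $R$ be a domain with $e=2$, and let $\widetilde R$ be its normalization. By Hochster's direct summand theorem, $A\to\widetilde R$ splits. The complement is reflexive of rank one, so $\widetilde R\cong A^2$. There are two possibilities.

* If $\mathfrak m\widetilde R=\mathfrak m_A\widetilde R$, then $e_{HK}(R)=2$. Also $R\neq\widetilde R$, so $s(R)=0$.
* Otherwise $\widetilde R/\mathfrak m\widetilde R=k$. Then $R=\widetilde R$ by Nakayama's lemma, so $R$ is a hypersurface of multiplicity two. Apply (F2) and (F3). ∎

The rest of this section proves Proposition 4.1. We use the following observation repeatedly.

**(L)** *If a quadratic form over a valuation ring with algebraically closed residue field has degenerate reduction, then it becomes degenerate after adding a form with coefficients in the maximal ideal.*

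To see this, lift a singular vector to a basis vector, and delete the monomials involving the corresponding variable.

From now on $(V,\mathfrak n,\kappa)$ is the valuation ring of $v$. Put
$$\Delta=\max_{\sigma\ne\tau}\ \min_j\ v(\sigma X_j-\tau X_j).$$
Since $\mathfrak m$ is integral over $(x)$, we have $v(\sigma X_j)\ge1$, and so $\Delta\ge1$. We choose $x$ *very general*, that is, outside countably many proper closed subsets of the space of choices.

### 4.1. A bound on Taylor coefficients

**Lemma 4.2.** *If $t\in K$ and $v(t)=\Delta$, then for every sheet $\sigma$ and every $j$,*
$$\big((X_j)_\sigma(tu)-\sigma X_j\big)/t\in V[[u]].$$

*Proof.* We use the fact that a homomorphism of affinoid algebras is finite if and only if its reduction is finite [BGR, 6.3.5, Theorem 1].

Let $\nu$ be a Rees valuation of $\mathfrak m$, normalized by $\nu(\mathfrak m)=1$. Let $\Omega$ be a completed algebraic closure of $(\operatorname{Frac}R,\nu)$, and let $a\in\Omega^n$ be the image of $(X_1,\dots,X_n)$. For each rational $\lambda>0$, choose $t_\lambda\in\Omega$ of value $\lambda$. Consider
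$$\Omega\langle U_1,\dots,U_n\rangle/\big(f(a+t_\lambda U):f\in\mathfrak a\big).$$
By the Jacobian criterion, $U=0$ is a smooth point of dimension $d$. Let $B$ be the quotient by the unique minimal prime through that point. It is an affinoid domain of dimension $d$.

Put $u_i=x_i(U)$. By Noether normalization on the reduction of $B$, the map $\Omega\langle u\rangle\to B$ is finite for general $x$. It is then injective, by dimension. There are countably many $(\nu,\lambda)$, and the algebras $B$ do not depend on $x$. So a very general $x$ works for all of them.

Given $\sigma$, take $\nu=v\circ\sigma$ and embed $K$ isometrically in $\Omega$ so that $\sigma$ becomes the inclusion. Let $\lambda>\Delta$. A point of $B$ over $u=0$ defines a sheet $\tau$ with $v(\tau X_j-\sigma X_j)\ge\lambda$ for all $j$. Thus $\tau=\sigma$, and the point is $U=0$. The fibre is reduced there, because the $dx_i$ are a basis of the differentials. Hence $B/(u)=\Omega$.

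It follows that $B$ has rank one over the normal domain $\Omega\langle u\rangle$, so $B=\Omega\langle u\rangle$. The power-bounded elements $U_j$ are therefore power series in $u$ with integral coefficients. By uniqueness of Taylor expansions,
$$U_j=\big((X_j)_\sigma(t_\lambda u)-\sigma X_j\big)/t_\lambda.$$
So for $i\geq1$ the coefficients of $(X_j)_{\sigma,i}$ have value at least $-(i-1)\lambda$. Let $\lambda$ decrease to $\Delta$. ∎

### 4.2. The case $\Delta>1$

Take a pair from Lemma 2.2 with $v(\delta)=\Delta$.

*Claim. Let $c\in L$ and $t\in K^\times$. If $\psi=\Phi(c)(\delta u)/t$ lies in $V[[u]]$, then its reduction $\bar\psi\in\kappa[[u]]$ is constant.*

Take a nontrivial relation $\sum b_jc^j=0$ with $b_j\in A$. It gives $\sum b_j(x+\delta u)t^j\psi^j=0$. Since $v(\delta)>1$, every nonzero $b\in A$ satisfies
$$b(x+\delta u)/b(x)\equiv1\pmod{\mathfrak n}$$
coefficientwise. Divide the relation by a term $b_jt^j$ of least value and reduce. We find that $\bar\psi$ is algebraic over $\kappa$, hence constant. This proves the claim.

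By Lemma 4.2, $\varphi_\sigma=(z_\sigma(\delta u)-\sigma z)/\delta$ and the analogous $\varphi_\tau$ lie in $V[[u]]$. Apply the claim with $c=t=\delta$. Then $\psi=1+\varphi_\sigma-\varphi_\tau$, so $\alpha\equiv\beta\pmod{\mathfrak n}$.

Next apply it with $c=\partial(\sigma z)/\partial x_i$ and $t=1$. Then $\psi=\partial\varphi_\sigma/\partial u_i$. The quadratic part of $\varphi_\sigma$ is $\delta z_{\sigma,2}$, so the reduction of this form has zero partial derivatives. That reduction is therefore zero if $p\ne2$, and a square if $p=2$.

In both cases $H$ reduces to the square of a linear form. By (L), the pair is degenerate.

### 4.3. The case $\Delta=1$: reduction to the tangent cone

Let $C=\operatorname{Spec}(\operatorname{gr}_{\mathfrak m}R)_{\rm red}\subset\mathbb A^n$, and let $Y$ be its projectivization. Then $Y$ has pure dimension $d-1\ge1$ and degree at most $e$. It is connected, since it is the reduced closed fibre of the blowup of a complete local domain. We will impose finitely many further genericity conditions on $x$. They depend only on $C$, so they can be imposed at the outset.

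Put $\xi=x/x_1\in K^d$. The algebraic closure of $k(\xi)$ in $K$ lies in $V$ and maps isomorphically onto $\kappa$. We identify it with $\kappa$. The projection $x:C\to\mathbb A^d$ is finite, and it is étale over $\xi$. For a point $P\in C(\kappa)$ over $\xi$ and a $\kappa$-linear form $z$, let
$$z_P(u)=z(P)+z_{P,1}+z_{P,2}+\cdots$$
be the expansion of $z$ on the branch of $C$ through $P$, over $\xi+u$.

By Lemma 4.2, the series $(X_j)_\sigma(x_1u)/x_1$ lie in $V[[u]]$. Their reductions satisfy the initial forms of all elements of $\mathfrak a$, so they define a branch of $C$ over $\xi+u$. Since $\Delta=1$, distinct sheets give distinct points over $\xi$. Thus $\deg Y=e\geq3$, and we have a bijection $\sigma\leftrightarrow P$ with
$$z_\sigma(x_1u)/x_1\equiv z_P(u)\pmod{\mathfrak n}.\tag{3}$$

It now suffices to find a valuation ring $W\supset k$ of $\kappa$, points $P,P'$ over $\xi$, and a $W$-linear form $z$ with $\varepsilon:=z(P)-z(P')\ne0$, such that:

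* **(a)** $P-P'\in\varepsilon W^n$, and $z_{P,1},z_{P',1}$ have coefficients in $W$;
* **(b)** $H_0+N$ is degenerate for some $N$ with coefficients in the maximal ideal of $W$, where
$$H_0=w^2+(z_{P,1}-z_{P',1})w-\varepsilon z_{P,2}.$$

Indeed, by (3) and (a), the corresponding sheets form a pair for the composite valuation ring $W+\mathfrak n$. By (3), the form $H$ has coefficients in $V$ and reduces to $H_0$ modulo $\mathfrak n$. By (b), and (L) applied over $V$ to $H+N$, this pair is degenerate.

Since $C$ is a cone, $z_P(t\xi+u)=(1+t)z_P(u/(1+t))$. Comparing terms of degrees one and two gives
$$z_{P,1}(\xi)=z(P),\qquad z_{P,2}(u+t\xi)=z_{P,2}(u).\tag{4}$$
In particular $z_{P,2}$ induces a form on $\kappa^d/\kappa\xi$.

**(D)** *If this induced form is degenerate, then $H_0$ is degenerate.*

In that case $z_{P,2}$ has a two-dimensional space of singular vectors. Some nonzero $\eta$ in this space is killed by $z_{P,1}-z_{P',1}$. Then $(\eta,0)$ is a singular vector of $H_0$.

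### 4.4. The three possibilities for $Y$

**Case 1: $Y$ is singular.** Fix a singular point $c\ne0$ of $C$. For general $x$ we have $x_1(c)\ne0$, and Lemma 2.2 applies to $\widehat{\mathcal O}_{C,c}$ with the parameters $x-x(c)$. It gives a valuation ring $V_1$, a coordinate $z$, and two points of $C(V_1)$. These lie over the generic point of $\mathbb A^d$, and both specialize to $c$.

Divide the two points by the unit $x_1$. We obtain points $P,P'$ over $\xi$, with coordinates in an algebraic closure of $k(\xi)$, which we identify with $\kappa$. Let $W=V_1\cap\kappa$.

Secant directions and tangent spaces of a cone are unchanged by scaling, so (a) holds. Since $P$ and $P'$ have the same specialization, $\varepsilon$ lies in the maximal ideal of $W$. By (4) and $\xi_1=1$, the vector $(\xi,0)$ is singular for $H_0-\varepsilon u_1w$. This proves (b).

In the remaining cases $Y$ is smooth and connected, hence irreducible.

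**Case 2: $Y$ is smooth, of codimension at least two in its linear span.** Inside that span, a general linear space of complementary dimension is spanned by its intersection with $Y$. So for general $x$ the points over $\xi$ are not collinear. Hence there is a two-dimensional space of $\kappa$-linear forms $z$, no nonzero member of which is constant on these points.

Fix $P$. The discriminant of $z_{P,2}$ on $\kappa^d/\kappa\xi$ is homogeneous of degree $d-1\ge1$ in $z$. Here and below we use the half-discriminant when the number of variables is odd, so that it detects degeneracy in every characteristic. It vanishes at some nonzero $z$ in our two-dimensional space.

Choose $P'$ with $z(P')\ne z(P)$, and take $W=\kappa$. Then (a) is automatic, and (b) follows from (D).

**Case 3: $Y=\{g=0\}$ is a smooth hypersurface of degree $e\ge3$ in its span $\mathbb P^d$.** The second fundamental form is a quadratic form on $T_Y$ with values in $\mathcal O_Y(e)$. Its discriminant is a section of
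$$\omega_Y^{2}\otimes\mathcal O_Y(e(d-1))=\mathcal O_Y((e-2)(d+1)).$$
This bundle is ample, so the form is degenerate at some $y\in Y(k)$.

A general line through $y$ is transverse to $Y$. To see this, choose coordinates $y_0,\dots,y_d$ with $y=(1:0:\dots:0)$. Suppose $\partial g/\partial y_0=0$. Smoothness at $y$ forces $p\mid e-1$, so $p\nmid e$. The other $d$ partial derivatives have a common zero in $\mathbb P^d$. By Euler's formula it is a singular point of $Y$, a contradiction. So $Y\cap\{\partial g/\partial y_0=0\}$ has dimension at most $d-2$. A general line through $y$ avoids this set away from $y$, and is not tangent at $y$.

For general $x$, it follows that $C\to\mathbb A^d$ is étale over $x(c)$, where $c$ is the lift of $y$ with $x_1(c)=1$. Choose any distinct $P,P'$ over $\xi$. The point $P$ embeds $k(Y)$ in $\kappa$. Let $W$ dominate $\mathcal O_{Y,y}$ under this embedding.

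Then $P$ specializes to $c$. By finiteness and étaleness, $P'$ specializes to a different point $c'$ over $x(c)$. Let $z$ be a $k$-linear form completing $x$ to coordinates on the span of $C$. Then $\varepsilon$ is a unit of $W$. By étaleness, $z_P$ and $z_{P'}$ have coefficients in $W$ and specialize to the expansions at $c$ and $c'$. In particular (a) holds.

The form induced by $z_{c,2}$ on $k^d/kx(c)$ is a nonzero multiple of the second fundamental form at $y$. By the argument for (D), the reduction of $H_0$ is degenerate. Now (L) gives (b).

This proves Proposition 4.1, and with it Theorem B. ∎

## 5. Proof of Theorem C

Now $k=\mathbb C$. For a real valuation $\nu$ centred at $o$, let $A_X(\nu)$ be its log discrepancy, and put
$${\rm vol}(\nu)=\lim_{m\to\infty}\frac{d!}{m^d}\,\ell\big(\mathcal O_{X,o}/\{\nu\ge m\}\big).$$
Chi Li's normalized volume is $\widehat{\rm vol}(o,X)=\inf A_X(\nu)^d\,{\rm vol}(\nu)$, the infimum being over those $\nu$ with $A_X(\nu)<\infty$.

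We use four published results.

* **Restriction** [Laz, §9.5]. Let $\Gamma$ be a smooth curve, and let $\mathfrak B$ be an ideal on $X\times\Gamma$ with nonzero restriction $\mathfrak b$ to a fibre $X$. Then $\mathcal J(X,\mathfrak b^c)\subset\mathcal J(X\times\Gamma,\mathfrak B^c)\cdot\mathcal O_X$.
* **Computing valuations** [JM, Theorem 7.3]. On a smooth variety, let $\mathfrak q\neq0$ be an ideal and $\mathfrak c_\bullet$ a graded sequence of ideals. Suppose ${\rm lct}^{\mathfrak q}(\mathfrak c_\bullet)=\lim m\,{\rm lct}^{\mathfrak q}(\mathfrak c_m)$ is finite. Then it equals $(A(\nu)+\nu(\mathfrak q))/\nu(\mathfrak c_\bullet)$ for some nontrivial valuation $\nu$. Here $\nu(\mathfrak c_\bullet)=\inf\nu(\mathfrak c_m)/m$.
* **Stable degeneration** [Bl, Xu, LX1, XZ1, XZ2]. A minimizer $\nu$ of the normalized volume exists and is unique up to scaling. Its associated graded ring is finitely generated and defines a klt cone with the same normalized volume. The weight valuation is a minimizer on that cone.
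* **Hypersurfaces** [LX2, Liu]. Theorem C holds for hypersurface singularities.

Embed an affine neighbourhood of $o$ in $\mathbb C^n$ with $o=0$, and apply §2 to the domain $R=\widehat{\mathcal O}_{X,o}$.

**Proposition 5.1.** *For every pair as in Lemma 2.2, with coordinate $z$, there is a valuation $\nu$ centred at $o$ such that*
$$\nu(\mathfrak m)\ge1,\qquad{\rm vol}(\nu)\le2,\qquad A_X(\nu)+\nu(z)\le d.$$

*Proof.* **Step 1: passing to a curve.** Consider the set of $(a,b)\in X\times X$ such that $x$ is étale at $a$ and $b$, $x(a)=x(b)$, and $z(a)\ne z(b)$. Embed it in an affine space by the functions
$$a_j,\quad b_j,\quad \gamma_j=\frac{a_j-b_j}{z(a)-z(b)},\quad\frac{\partial z}{\partial x_i}(a),\quad\frac{\partial z}{\partial x_i}(b).$$
The pair gives a $K$-point of this set with all coordinates in $V$, and with $a_j,b_j\in\mathfrak n$. So the closure of the set meets $\{a=b=0\}$.

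Hence there are a smooth affine pointed curve $(\Gamma,0)$ and maps $a,b:\Gamma\to X$ with $a(0)=b(0)=o$, such that $(a,b)$ lies generically in the set and all the displayed functions are regular on $\Gamma$.

**Step 2: limit ideals.** Let $\mathfrak P_a,\mathfrak P_b$ be the ideals of the two graphs in $X\times\Gamma$. Using symbolic powers, put $\mathfrak B_m=\mathfrak P_a^{(m)}\cap\mathfrak P_b^{(m)}$. Let $\mathfrak b_m$ be its restriction to $X\times\{0\}$. The quotient by $\mathfrak B_m$ is finite and torsion-free over $\Gamma$, hence flat. So $\mathfrak b_\bullet$ is a graded sequence of $\mathfrak m$-primary ideals, with
$$\ell(\mathcal O_X/\mathfrak b_m)=2\binom{m+d-1}{d}.\tag{5}$$

The functions $X_j-b_j-\gamma_j(z-z(b))$ and $x_i-x_i(b)$ lie in $\mathfrak B_1$. Hence $\mathfrak m=\mathfrak b_1+(z)$ and $x_i\in\mathfrak b_1$. Since $\mathfrak b_1$ has colength two, $z\notin\mathfrak b_1$.

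The tangent equation
$$z-z(a)-\sum_i\frac{\partial z}{\partial x_i}(a)\,(x_i-x_i(a))$$
lies in $\mathfrak P_a^{(2)}$, and similarly for $b$. Restricting the product of these two equations gives $(z-f)(z-f')\in\mathfrak b_2$ for some $f,f'\in\mathfrak b_1$.

It follows that every valuation with $\nu(\mathfrak b_\bullet)=1$ has $\nu(z)\ge1$, and hence $\nu(\mathfrak m)\ge1$. By (5), it also has ${\rm vol}(\nu)\le2$.

**Step 3: the discrepancy bound.** The two graphs have codimension $d$ and lie generically in the smooth locus. So $\mathcal J(\mathfrak B_{dm}^{1/m})\subset\mathfrak P_a\cap\mathfrak P_b=\mathfrak B_1$. By restriction, $\mathcal J(\mathfrak b_{dm}^{1/m})\subset\mathfrak b_1$, so this multiplier ideal does not contain $z$. Thus for each $m$ some divisorial valuation $\nu_m$ satisfies
$$A_X(\nu_m)+\nu_m(z)\le\nu_m(\mathfrak b_{dm})/m.\tag{6}$$

Take a log resolution $X'\to X$. Write $K_{X'/X}=D_1-D_2$ with $D_1=\lceil K_{X'/X}\rceil$. Both divisors are effective, since $X$ is klt. Put
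$$\mathfrak q=z\,\mathcal O_{X'}(-D_1),\qquad\mathfrak c_m=\mathfrak b_{dm}\,\mathcal O_{X'}(-\lceil mD_2\rceil).$$
For divisible $m$, inequality (6) gives $m\,{\rm lct}^{\mathfrak q}(\mathfrak c_m)\le1$. So ${\rm lct}^{\mathfrak q}(\mathfrak c_\bullet)\le1$, and a computing valuation satisfies
$$A_X(\nu)+\nu(z)\le d\,\nu(\mathfrak b_\bullet).$$
Since $A_X(\nu)>0$, we may rescale so that $\nu(\mathfrak b_\bullet)=1$. Step 2 completes the proof. ∎

The valuation in Proposition 5.1 has $A_X(\nu)\le d-1$. This proves $\widehat{\rm vol}(o,X)\le2(d-1)^d$.

**The equality case.** Suppose equality holds. It suffices to show that $o$ is a hypersurface singularity. Embedding dimension cannot decrease under stable degeneration. So we may assume that $X$ is a cone whose weight valuation ${\rm wt}$ is the minimizer. This cone is singular, since a smooth point has normalized volume $d^d>2(d-1)^d$.

Choose minimal homogeneous generators $X_j$, and scale the weights so that the least weight is $1$. For any pair as in Lemma 2.2, the valuation in Proposition 5.1 must be a minimizer, with $\nu(z)=\nu(\mathfrak m)=1$ and ${\rm vol}(\nu)=2$. By uniqueness, $\nu={\rm wt}$. Thus ${\rm vol}({\rm wt})=2$, and
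$$\text{for }\sigma\neq\tau,\text{ only coordinates of weight one can minimize }v(\sigma X_j-\tau X_j).\tag{7}$$

Let $x_i'$ be the weight-one part of $x_i$. By (7), the reduction of $(\sigma X-\tau X)/\delta$ is a nonzero vector supported on the weight-one coordinates. It is killed by all the $x_i'$. These are $d$ general linear forms in those coordinates, so there are more than $d$ such coordinates, and the $x_i'$ are linearly independent.

Let $h$ be a coordinate of weight greater than one, and put $h_0=\frac1e\sum_\sigma\sigma h\in\mathfrak m_A$. By (7), $v(\sigma h-h_0)>1$ for every sheet $\sigma$. So the $i$-th coefficient of the characteristic polynomial of $h-h_0$ over $A$ lies in $\mathfrak m_A^{i+1}$. Hence
$$(h-h_0)^e\in\mathfrak m^{e+1}.$$
This gives ${\rm wt}(h-h_0)>1$, and so ${\rm wt}(h_0)>1$. As the $x_i'$ are independent, $h_0\in\mathfrak m_A^2$. Therefore $h$ is nilpotent in $\operatorname{gr}_{\mathfrak m}R$.

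Consequently $d$ general forms of weight one generate a reduction of $\mathfrak m$. The coordinate ring of the cone is Cohen–Macaulay, so it is graded free of rank $e$ over the polynomial ring in these forms. Thus $e={\rm vol}({\rm wt})=2$. A Cohen–Macaulay singularity of multiplicity two is a hypersurface. This proves Theorem C. ∎
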